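\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem~\ref{Thm:Main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{prob}[thm]{Problem}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tX}{\widetilde X}
\newcommand{\bX}{\overline X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title[Random groups are virtually square complex groups]{Low-density random groups \\ are virtually square complex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

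\begin{abstract}
We prove that a random group of small positive density has a finite-index subgroup acting freely and cocompactly on a CAT(0) square complex, and freely on a product of two trees. The same holds for every finite presentation whose pieces are sufficiently short compared with its shortest relator. The proof builds a random system of walls by a Riesz product, and makes it periodic by means of Dehn filling and a hierarchy.
\end{abstract}

\maketitle

\section{Introduction}

In Gromov's density model \cite[Chapter 9]{Gromov}, one fixes $m \geq 2$ generators and a density $d \in (0,1)$, and imposes $\lfloor (2m-1)^{d\ell} \rfloor$ relators chosen at random among the cyclically reduced words of length $\ell$. A property holds \emph{with overwhelming probability} if its probability tends to $1$ as $\ell \to \infty$.

Wise showed that finitely presented $C'(\frac16)$ groups act properly and cocompactly on CAT(0) cube complexes \cite{WiseSC}. This covers random groups at density $d<\frac1{12}$, and Ollivier and Wise extended the range to $d<\frac16$ \cite{OW}. By Agol's theorem \cite{Agol}, all these groups are virtually special.

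The cube complexes in question have large dimension, and this cannot be avoided. Jankiewicz constructed, for each $n$, a $C'(\frac16)$ group with no proper action on an $n$--dimensional CAT(0) cube complex \cite{Jankiewicz}. Dahmani, Guirardel and Przytycki proved that a random group fixes a point whenever it acts on a tree \cite{DGP}. Munro proved the same for CAT(0) cube complexes of any fixed dimension, provided that there are sufficiently many generators \cite{Munro}.

These lower bounds do not pass to finite-index subgroups, which is where the theory of special groups operates. They leave open whether the dimension must still tend to infinity with $\ell$ when one is allowed to take a finite cover. We show that at low density it need not: the dimension drops all the way to two.

\subsection{Main result}
A \emph{$\mathcal{VH}$--complex} is a square complex whose edges are divided into vertical and horizontal ones, so that the two types alternate around each square.

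\begin{thm}\label{Thm:Main}
Let $G$ have a finite presentation in which every piece has length at most $p$ and every relator has length at least $600p$, for some integer $p \geq 1$. Then a finite-index subgroup $G' \leq G$ is the fundamental group of a compact non-positively curved $\mathcal{VH}$--complex. Moreover, $G'$ acts freely on a product of two simplicial trees, with quasi-isometrically embedded orbits.
\end{thm}

There is no restriction on the number of relators, and relators may be proper powers. The trees are not claimed to be locally finite. For random groups we obtain the following.

\begin{cor}\label{Cor:Random}
Let $0<d<\frac1{1200}$. With overwhelming probability, a random group at density $d$ has a finite-index subgroup $G'$ such that:
\begin{enumerate}[\:\: $(1)$]
\item $G'$ acts freely and cocompactly on a CAT(0) square complex, and freely on a product of two trees;
\item $G'$ splits as a finite graph of finitely generated free groups;
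\item $G'$ embeds in the right-angled Artin group of a finite bipartite graph;
\item $G'$ has a free normal subgroup with free quotient.
\end{enumerate}
\end{cor}

Dimension two is optimal, because these groups are not virtually free. We are not aware of any earlier bound on the dimension that is independent of $\ell$, at any positive density.

Two earlier results point in a similar direction. Brown, following Gromov, showed that a group whose pieces are shorter than one sixth of its shortest relator acts geometrically on a $2$--dimensional CAT($-1$) complex \cite{Brown}. That complex is not cubical, and it provides no splittings. Kielak and Linton showed that many small-cancellation groups are virtually free-by-cyclic \cite{KL}. Their theorem requires the second $\ell^2$--Betti number to vanish, which fails at positive density.

\subsection{The walls and the constants}
The squares come from a simple picture. Suppose that the Cayley graph has been colored with two colors, so that a quarter turn of any relator exchanges the colors and every relator contains a long monochromatic arc. Then each $2$--cell can be treated as a rectangle: points of one color are joined by vertical chords, and points of the other by horizontal chords. The chords assemble into walls, and walls of the same color are disjoint. Wise's walls join antipodal points; the idea of choosing other pairings appears in the work of Mackay and Przytycki \cite{MP}.

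The difficulty is to find such a coloring that is invariant under a finite-index subgroup. At positive density, each edge lies in exponentially many relators, so there are far more constraints than variables. We first construct an invariant \emph{random} coloring that satisfies all the constraints, and then pass to a periodic one.

We have not optimized the constant $600$. The argument needs a quarter of each relator to contain six blocks, each much longer than a piece, and it does not approach the range $d<\frac16$ of \cite{OW}.

\subsection{Periodic labelings}
The passage from random to periodic colorings rests on a general statement. If $G$ acts on a set $\cE$ and $\Omega$ is a finite set, then $G$ acts on the space $\Omega^\cE$ of \emph{labelings} by $(g\omega)(e)=\omega(g^{-1}e)$.

\begin{thm}\label{Thm:Periodic}
Let $G$ be a hyperbolic group that is the fundamental group of a compact special cube complex. Let $K \lhd G$ contain a finite-index subgroup of every hyperplane stabilizer. Suppose that $G$ acts on $\cE$ with finitely many orbits, and that $\mu$ is a $G$--invariant probability measure on the set of $K$--invariant labelings in $\Omega^\cE$.

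Then for every finite $\Delta \subset \cE$ there is a labeling $\omega$ with finite $G$--orbit, such that the pattern $(g\omega)|_\Delta$ has positive $\mu$--probability for every $g \in G$.
\end{thm}

The proof adapts Agol's method of solving gluing equations along a hierarchy by means of an invariant measure \cite{Agol}. For free groups, the passage from invariant measures to periodic points goes back to Bowen \cite{Bowen}.

\subsection{Overview}
Section~\ref{Sec:Walls} gives a criterion for a pairing of points on the relators to cubulate the group. We use it twice: for an auxiliary cubulation of large dimension, and for the final one. In Section~\ref{Sec:Filling}, we use Dehn filling to find a cover of the presentation complex in which the auxiliary walls are compact, while certain chains of $2$--cells still escape to infinity. In Section~\ref{Sec:Random}, this escape property allows us to define a random labeling of the cover as a Riesz product. Section~\ref{Sec:Periodic} proves Theorem~\ref{Thm:Periodic}, and Section~\ref{Sec:Squares} proves Theorem~\ref{Thm:Main} and Corollary~\ref{Cor:Random}. Section~\ref{Sec:Problems} lists some problems.

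\section{Chains and walls}\label{Sec:Walls}

This section contains the small-cancellation arguments. They are variations on those of \cite{WiseSC}, and lead to the cubulation criterion of Proposition~\ref{Prop:Cubulate}.

\begin{conv}\label{Conv}
Let $\tX$ be the Cayley complex of a presentation as in Theorem~\ref{Thm:Main}, where $2$--cells with the same boundary are identified. A \emph{cell} always means a $2$--cell. We subdivide each edge into four edges of length $1$, and multiply $p$ by $4$. Thus $p \geq 4$, and each cell $R$ is bounded by an embedded cycle $\partial R$ whose length $|R| \geq 600p$ is divisible by $4$. We may assume that there is at least one cell, and we set $L=\max |R|$.

The group is hyperbolic, and it is residually finite by \cite{WiseSC, Agol}. Replacing it by a finite-index subgroup, we assume that $G$ is torsion-free and that each closed cell embeds in $X=G\backslash \tX$.
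\end{conv}

\subsection{Tame paths}
All paths lie in the $1$--skeleton. They may begin or end in the interior of an edge, unless they are called edge paths. A path is \emph{reduced} if it does not backtrack. An \emph{overlap} of a reduced path with a cell $R$ is a subpath lying in $\partial R$. We use two standard facts.

\begin{enumerate}[\:\: (a)]
\item A reduced path lying in two distinct cells has length at most $p$.
\item (Greendlinger's lemma.) A nontrivial reduced path in $\tX$ whose endpoints coincide has an overlap of length at least $|R|-3p$ with some cell $R$.
\end{enumerate}
In (b), the path need not be cyclically reduced, and the overlap does not pass through the basepoint. See \cite[Section V.4]{LS} or \cite[Theorem 9.4]{MW}.

\begin{defn}[Tame and thin paths]
A reduced path in $\tX$ is \emph{tame} if its overlaps with each cell $R$ have length at most $\frac12|R|+2p$. It is \emph{thin} if all its overlaps have length less than $10p$.
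\end{defn}

Geodesics and thin paths are tame. By Greendlinger's lemma, tame paths are embedded.

\begin{lem}\label{Lem:Fork}
Let $\gamma \neq \eta$ be tame paths with the same endpoints, and let $v$ be the end of their maximal common initial subpath. Then there is a cell $R$ such that $\gamma$ and $\eta$ continue from $v$ along $\partial R$ in opposite directions, for a total length of at least $|R|-3p$. Each of them follows $\partial R$ for length at least $\frac12|R|-5p$.
\end{lem}

\begin{proof}
Let $\gamma',\eta'$ be the parts after $v$. Greendlinger's lemma applies to the reduced closed path $(\gamma')^{-1}\eta'$. By tameness, at most $\frac12|R|+2p$ of the resulting overlap lies on either side of $v$.
\end{proof}

\begin{lem}\label{Lem:Quad}
Let $\gamma$ be a tame edge path and $\eta$ a thin edge path. Let $\alpha$ and $\alpha'$ be edge paths joining the initial and terminal points of $\gamma$ to those of $\eta$, and let $r=|\alpha|+|\alpha'|$. Then all but at most $Lr$ edges of $\gamma$ are edges of $\eta$. In particular, tame paths are uniform quasigeodesics.
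\end{lem}

\begin{proof}
We use induction on $r$, and then on $|\gamma|$. Consider the closed path $\gamma\alpha'\eta^{-1}\alpha^{-1}$. If it has a backtrack involving an edge of $\alpha$ or $\alpha'$, then cancelling the backtrack decreases $r$ and removes at most one edge from $\gamma$. Any other backtrack is a common last edge of $\gamma$ and $\eta$, which we delete from both.

So suppose that the closed path is reduced and nontrivial. It has an overlap $Q$ of length $|R|-3p$ with a cell $R$. At most $\frac12|R|+2p$ edges of $Q$ belong to $\gamma$, and at most $10p$ belong to $\eta$. Hence more than $3p$ belong to $\alpha$ and $\alpha'$. Replace $Q$ by the complementary arc of $\partial R$, of length $3p$. This gives a configuration with smaller $r$, in which $\gamma$ has lost at most $L$ edges, and $\eta$ is replaced by a subpath or a trivial path. This completes the induction.

For the last assertion, take $\eta$ and $\alpha$ trivial and $\alpha'$ geodesic.
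\end{proof}

\begin{defn}[Chains]
A \emph{chain} in a cover of $X$ is a sequence $x_0,R_1,x_1,\dots,R_n,x_n$, where the $R_i$ are cells with $R_i \neq R_{i+1}$, and $x_{i-1},x_i$ are points of $\partial R_i$. Its \emph{spans} are the distances $s_i$ between $x_{i-1}$ and $x_i$ in the circle $\partial R_i$. We always require $s_i>7p$.

The \emph{path} of a chain in $\tX$ is obtained by joining $x_{i-1}$ to $x_i$ by a shortest arc of $\partial R_i$, and cancelling backtracks.
\end{defn}

\begin{lem}\label{Lem:Chain}
The path of a chain in $\tX$ is a concatenation $\gamma_1\cdots\gamma_n$, where $\gamma_i \subset \partial R_i$ is obtained from the $i$th arc by removing length at most $p$ at each end. Any overlap of length greater than $2p$ is an overlap with some $R_i$, and has length at most $s_i+2p$. In particular, the path is tame.
\end{lem}

\begin{proof}
The segment cancelled at $x_i$ lies in both $R_i$ and $R_{i+1}$, so it has length at most $p$. Thus $|\gamma_i| \geq s_i-2p>5p$. Let $Q$ be an overlap with $R$. If $Q$ meets every $\gamma_i$ in length at most $p$, then it meets at most two of them, so $|Q| \leq 2p$. If it meets $\gamma_i$ in length greater than $p$, then $R=R_i$. In that case it meets each of $\gamma_{i\pm1}$ in length at most $p$.
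\end{proof}

\subsection{A cubulation criterion}
Each edge has two \emph{nodes}, namely the points at distance $\frac14$ from its ends. A \emph{pairing} assigns to each cell $R$ a partition of the nodes of $\partial R$ into pairs of \emph{partners}. We regard $R$ as a round disc, and join partners by a straight chord. Consider the abstract graph whose vertices are the nodes of $\tX$ and whose edges are the chords. Its components, and their images in $\tX$, are called \emph{walls}.

For an arc $J \subset \partial R$ that is a union of edges, let $J^-$ be obtained by deleting $p$ edges at each end, and let $J^+$ be obtained by adding $4p$ edges at each end.

\begin{defn}[Admissible pairings]\label{Def:Admissible}
A pairing is \emph{admissible} if the following hold in every cell $R$.
\begin{enumerate}[\:\: (P1)]
\item Partners are at distance greater than $7p$ in $\partial R$.
\item For every arc $J$ that is a union of edges, with $3p \leq |J| \leq \frac12|R|$, some node of $J^-$ has its partner outside $J^+$.
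\end{enumerate}
\end{defn}

\begin{prop}\label{Prop:Cubulate}
Consider a $G$--invariant admissible pairing. Each wall is an embedded tree that separates $\tX$ into two components, and its stabilizer is a quasiconvex free subgroup acting cocompactly on it. The action of $G$ on the dual CAT(0) cube complex is free and cocompact.
\end{prop}

\begin{proof}
A node lies on only one chord in each cell. By (P1), a non-backtracking path in a wall therefore determines a chain. We claim that its cells are distinct. Otherwise, choose $R_i=R_j$ with $j-i \geq 2$ minimal. Let $\gamma$ be the path of the chain $x_i,R_{i+1},\dots,R_{j-1},x_{j-1}$, and let $\alpha$ be a shortest arc of $\partial R_i$ with the same endpoints. The overlaps of $\gamma$ with $R_i$ have length at most $2p$, so $\gamma \neq \alpha$. The cell given by Lemma~\ref{Lem:Fork} has a long overlap with $\alpha$, so it equals $R_i$. It also has a long overlap with $\gamma$, which is a contradiction.

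Thus each wall is a tree with at most one chord in each cell. It is embedded and two-sided, so it separates the simply connected complex $\tX$ into two components. There are finitely many orbits of nodes, so the stabilizer of a wall acts freely and cocompactly on it. Any two nodes of a wall are joined by a tame path that stays within distance $L$ of the wall. By Lemma~\ref{Lem:Quad} and hyperbolicity, walls are quasiconvex. Sageev's theorem \cite{Sageev} now shows that the action on the dual cube complex is cocompact.

It remains to show that the number of walls separating two vertices grows linearly with their distance. This implies that the action is proper \cite[Section 5]{HruskaWise}, and hence free. Let $\gamma$ be a geodesic edge path.

\smallskip
\emph{Claim. Suppose that the wall through a node $x_0 \in \gamma$ meets $\gamma$ in another node. Then $x_0$ lies in an overlap of $\gamma$ with a cell $R_1$ that comes within distance $4p$, in $\partial R_1$, of the partner of $x_0$ in $R_1$.}
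\smallskip

Let $x_0,R_1,\dots,x_n$ be the chain in the wall that leads to the other node, and let $\eta=\eta_1\cdots\eta_n$ be its path. Let $\gamma'$ be the part of $\gamma$ between these nodes, oriented from $x_0$ to $x_n$. If $\gamma'$ follows $\eta_1$ to within $p$ of its end, then it comes within $2p$ of $x_1$, and we are done. Otherwise, the cell given by Lemma~\ref{Lem:Fork} shares length greater than $p$ with $\eta_1$, so it is $R_1$. Since $\gamma'$ does not backtrack, the two paths must diverge at $x_0$. The path $\eta$ follows $\partial R_1$ for length at most $s_1+p$. Hence $\gamma'$ follows $\partial R_1$ in the opposite direction for length at least $|R_1|-s_1-4p$, which proves the claim.

By (P1), the overlap in the claim has length greater than $3p$. Now let $z$ be any node of $\gamma$. If $z$ lies in no overlap of length at least $3p$, then its wall meets $\gamma$ only once. Otherwise, $z$ lies in a maximal overlap $J$ with a cell $R$, where $3p \leq |J| \leq \frac12|R|$. Let $z' \in J^-$ be the node given by (P2). An overlap of length at least $3p$ that contains $z'$ shares length greater than $p$ with $J$, so it can only be an overlap with $R$. By the claim, the wall through $z'$ meets $\gamma$ only once.

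Therefore every node of $\gamma$ is within $L$ of a node whose wall crosses $\gamma$ exactly once. Each such wall separates the endpoints of $\gamma$, and this gives the linear bound.
\end{proof}

\subsection{The auxiliary walls}\label{Sec:Aux}
Orient the cells $G$--equivariantly, and number the edges of each cell cyclically. The \emph{auxiliary pairing} matches the first node of the $i$th edge with the second node of the $(i+7p)$th edge. Partners are at distance $7p+\frac12$, so (P1) holds. If $J=[0,m]$, then the node $m-p-\frac34 \in J^-$ has partner $m+6p-\frac14$, which lies outside $J^+$. So (P2) holds.

By Proposition~\ref{Prop:Cubulate} and Agol's theorem \cite[Theorem 1.1]{Agol}, we may replace $G$ by a finite-index subgroup for which the quotient of the dual cube complex is compact and special. We do so from now on. The hyperplane stabilizers are the stabilizers of the \emph{auxiliary walls}.

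A chain is \emph{wide} if all its spans are at least $12p$. Wide chains cannot follow auxiliary walls:

\begin{lem}\label{Lem:Transverse}
For every $r$, there is a bound on the length of any subpath of the path of a wide chain that lies in the $r$--neighborhood of an auxiliary wall.
\end{lem}

\begin{proof}
Let $\gamma$ be such a subpath. Choose nodes of the wall close to the ends of $\gamma$, and let $\eta$ be the path of the chain that joins them in the wall. By Lemma~\ref{Lem:Chain}, the overlaps of $\eta$ have length at most $9p+\frac12$, so $\eta$ is thin. Trim $\gamma$ and $\eta$ to edge paths. By Lemma~\ref{Lem:Quad}, the number of edges of $\gamma$ outside $\eta$ is bounded in terms of $r$. Both paths are embedded, so if $\gamma$ is long enough they share a subpath of length $2L$. This subpath contains one of the arcs $\gamma_i$ of the wide chain. But $|\gamma_i| \geq 10p$, contradicting the thinness of $\eta$.
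\end{proof}

\section{Making the walls compact}\label{Sec:Filling}

The goal of this section is the following statement.

\begin{prop}\label{Prop:Cover}
There is a normal subgroup $K \lhd G$, containing a finite-index subgroup of the stabilizer of every auxiliary wall, such that $\bX=K\backslash\tX$ has the following property. For every $r$, there is a bound on the number of cells in a wide chain in $\bX$ whose endpoints are at distance at most $r$.
\end{prop}

Agol, Groves and Manning showed how to make a virtually special quasiconvex subgroup finite by iterated Dehn filling. We check that paths transverse to the subgroup remain quasigeodesic during this process.

\subsection{Dehn filling}
The \emph{height} of a subgroup $H \leq \Gamma$ is the largest number of distinct cosets $g_iH$ such that $\bigcap g_iHg_i^{-1}$ is infinite. A quasiconvex subgroup of a hyperbolic group has finite height, and has height $0$ exactly when it is finite. The \emph{cusped space} of a relatively hyperbolic group is obtained by attaching combinatorial horoballs to the peripheral cosets in a Cayley graph \cite{GM08}. It is a locally finite hyperbolic graph.

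The next theorem collects the properties of a cofinal sequence of long $H$--fillings, chosen by means of Wise's Malnormal Special Quotient Theorem \cite{WiseHierarchy}. See \cite[Section 4]{AGM} and, for groups with torsion, \cite[Appendix A]{Agol}. For the uniformity of $\delta$ and $\kappa$, see also \cite[Sections 2 and 4]{GM21}.

\begin{thm}\label{Thm:AGM}
Let $\Gamma$ be hyperbolic, and let $H \leq \Gamma$ be infinite, quasiconvex and virtually special. Then $\Gamma$ is hyperbolic relative to finitely many quasiconvex subgroups, each virtually conjugate into $H$. Let $\Sigma$ be the cusped space. There are constants $\delta,\kappa$ and Dehn fillings $\varphi_n \colon \Gamma \to \Gamma_n$, with cusped spaces $\Sigma_n$, such that:
\begin{enumerate}[\:\: $(1)$]
\item $\Gamma_n$ is hyperbolic, and $\varphi_n(H)$ is quasiconvex, virtually special, and of smaller height than $H$.
\item $\Sigma_n$ is $\delta$--hyperbolic, and the natural map $\Sigma \to \Sigma_n$ restricts to an isometry between the balls of radius $n$ about the identity.
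\item On any geodesic of $\Sigma_n$ with endpoints in $\varphi_n(H)$, every point of $\Gamma_n$ is within $\Sigma_n$--distance $\kappa$ of $\varphi_n(H)$.
\item If $g \in \Gamma \smallsetminus H$, then $\varphi_n(g) \notin \varphi_n(H)$ for all large $n$.
\end{enumerate}
\end{thm}

\begin{defn}[Transverse words]
Let $\cL$ be a set of words in finitely many elements of $\Gamma$, closed under taking subwords. An \emph{$\cL$--path} is a path in the Cayley graph, starting anywhere, whose label lies in $\cL$. We say that $\cL$ is \emph{transverse} to $H$ if:
\begin{enumerate}[\:\: (T1)]
\item the $\cL$--paths are uniform quasigeodesics;
\item for every $r$, the $\cL$--paths whose vertices lie in the $r$--neighborhood of $H$ have bounded length.
\end{enumerate}
\end{defn}

This notion is unaffected by enlarging the generating set. Condition (T2) implies the same condition for every left coset of $H$, with the same bound.

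\begin{lem}\label{Lem:Filling}
Let $H$ be a virtually special quasiconvex subgroup of a hyperbolic group $\Gamma$, and let $\cL$ be transverse to $H$. Then $\Gamma$ has a quotient in which the image of $H$ is finite and the $\cL$--paths are uniform quasigeodesics.
\end{lem}

\begin{proof}
By induction on the height, it suffices to show that $\cL$ is transverse to $\varphi_n(H)$ in $\Gamma_n$ for large $n$, in the notation of Theorem~\ref{Thm:AGM}.

First we check that $\cL$--paths are uniform quasigeodesics in $\Sigma$. Let $\gamma$ be an $\cL$--path, and let $\sigma$ be a geodesic of $\Sigma$ with the same endpoints. By (T1), the points of $\sigma \cap \Gamma$ lie within uniformly bounded word distance of $\gamma$; see \cite[Sections 7--8]{Hruska}. Two consecutive such points are either adjacent or in a common peripheral coset. In the second case, the corresponding subpath of $\gamma$ lies in a uniform neighborhood of that coset, by quasiconvexity. Hence it lies in a uniform neighborhood of a coset of $H$, and has bounded length by (T2). So the word distance between the ends of $\gamma$ is at most a constant times $|\sigma|$, as required.

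By (2), $\cL$--paths in $\Sigma_n$ are $n$--local quasigeodesics, with constants independent of $n$. For large $n$, the local-to-global principle shows that they are quasigeodesics in $\Sigma_n$, again with constants independent of $n$. Word distance dominates distance in $\Sigma_n$, so (T1) holds in $\Gamma_n$.

Suppose that (T2) fails in $\Gamma_n$ for infinitely many $n$. For each such $n$, there are arbitrarily long $\cL$--paths in some fixed neighborhood of $\varphi_n(H)$. Join points of $\varphi_n(H)$ near the ends of such a path by a geodesic $\sigma$ of $\Sigma_n$. Outside end segments of bounded length, the path lies within a distance of $\sigma$ that is independent of $n$. Geodesics in combinatorial horoballs are uniformly close to paths that descend, take at most three horizontal steps, and ascend \cite[Lemma 3.10]{GM08}. So a point of $\sigma$ near the Cayley graph is uniformly near $\sigma \cap \Gamma_n$. By (3), there are therefore arbitrarily long $\cL$--paths within a $\Sigma_n$--distance of $\varphi_n(H)$ that is independent of $n$. By (2) and the local finiteness of $\Sigma$, their vertices are within word distance $r_0$ of $\varphi_n(H)$, where $r_0$ is also independent of $n$.

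By (T2) in $\Gamma$, choose $m$ so that no $\cL$--path of length $m$ has all its vertices in the $r_0$--neighborhood of $H$. By (4), choose $n$ as above so large that $\varphi_n(g) \in \varphi_n(H)$ implies $g \in H$ whenever $|g| \leq m+2r_0$. We have a word of $\cL$ with prefixes $w_0=1,w_1,\dots,w_m$, an element $x \in \Gamma_n$, and words $a_j$ of length at most $r_0$, such that $x\varphi_n(w_ja_j) \in \varphi_n(H)$ for all $j$. Then $\varphi_n(a_0^{-1}w_ja_j) \in \varphi_n(H)$, so $a_0^{-1}w_ja_j \in H$. The path in $\Gamma$ with vertices $a_0^{-1}w_j$ contradicts the choice of $m$.
\end{proof}

\subsection{The cover}
To treat all the walls at once, we combine their stabilizers into a free product, much as in \cite[Section 4]{Agol}.

\begin{proof}[Proof of Proposition~\ref{Prop:Cover}]
Choose a maximal tree in $X^{(1)}$, and use the remaining edges as generators of $G$. Collapsing the lifts of this tree gives quasi-isometries from $\tX$ and its quotients by normal subgroups to the corresponding Cayley graphs. Let $\cL$ consist of the words read along edge subpaths of paths of wide chains. Let $H_1,\dots,H_k$ be the stabilizers of representatives of the orbits of auxiliary walls. By Lemmas~\ref{Lem:Quad}, \ref{Lem:Chain} and~\ref{Lem:Transverse}, the set $\cL$ is transverse to every $H_i$.

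Set
\[
\Gamma=G * \langle t_1\rangle * \dots * \langle t_k\rangle, \qquad H=t_1H_1t_1^{-1} * \dots * t_kH_kt_k^{-1} \leq \Gamma .
\]
Then $\Gamma$ is hyperbolic, and $H$ is a finitely generated free group. Normal forms show that $H$ is quasiconvex, and that its closest-point projection to any coset of $G$ is either a point or a coset of some $H_i$. Every $\cL$--path stays in one coset of $G$, and every path from $H$ to that coset passes through the projection. Hence $\cL$ is transverse to $H$.

Let $K$ be the intersection of $G$ with the kernel of the quotient given by Lemma~\ref{Lem:Filling}. Each $H_i$ has finite image in $G/K$, and $\cL$--paths are uniform quasigeodesics in $G/K$. A wide chain of $n$ cells in $\bX$ lifts to a wide chain in $\tX$, whose path has length at least $10pn$. So the distance in $\bX$ between its endpoints grows linearly with $n$.
\end{proof}

\section{A random labeling}\label{Sec:Random}

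Set $b=24p$ and $\Omega=\{\ast,0,1\}$. We will label edges by elements of $\Omega$. An edge labeled $\ast$ is \emph{blank}, and other edges are \emph{marked}. In Section~\ref{Sec:Squares}, the color will change across the edges labeled $1$.

\begin{defn}[Good labelings]\label{Def:Good}
A labeling of the edges of $\partial R$ is \emph{good} if:
\begin{enumerate}[\:\: $(1)$]
\item it is invariant under the rotation of $\partial R$ through $\frac14|R|$ edges;
\item every arc of $\frac14|R|$ edges contains an odd number of edges labeled $1$;
\item some arc of $b$ edges is entirely blank.
\end{enumerate}
\end{defn}

\subsection{One cell}
Let $\pi$ be the probability measure on $\Omega$ with $\pi(\ast)=2^{-1/b}$ and $\pi(0)=\pi(1)$. If labels are independent with law $\pi$, then an arc of $b$ edges is blank with probability $\frac12$. The next lemma says that goodness can be imposed without being visible on any such arc.

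\begin{lem}\label{Lem:OneCell}
For each cell $R$, there is a probability measure $\nu_R$ on the good labelings of $\partial R$ such that, on every arc of $b$ edges, the labels are independent with law $\pi$.
\end{lem}

\begin{proof}
We label a cycle of length $\frac14|R|$, and lift the labeling to its fourfold cover $\partial R$. Since $\frac14|R| \geq 150p>6b$, we may divide the cycle into six consecutive blocks of $b$ edges, followed by a remainder. Choose independent uniform $u,v \in \{0,1\}$, and set
\[
(a_1,\dots,a_6)=(u,\ v,\ u,\ 1-v,\ 1-u,\ 1-v).
\]
Each $a_i$ is uniform, and $a_i$ is independent of $a_{i+1}$, with indices taken modulo $6$.

Given these bits, choose the set of marked edges independently in each block and in the remainder, as follows. In the remainder, use the product law determined by $\pi$. If $a_i=0$, leave block $i$ blank. If $a_i=1$, use the product law on block $i$, conditioned to have a marked edge. Finally, assign values in $\{0,1\}$ to the marked edges, uniformly among the assignments with odd sum. Block $1$ or block $5$ is blank, so the lifted labeling is good.

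Let $U$ be an arc of $b$ edges. It meets at most two blocks, and these are consecutive modulo $6$. So the set of marked edges in $U$ has the product law. Also, at least one of the pairs $(a_1,a_3)$, $(a_2,a_5)$, $(a_4,a_6)$ equals $(1,1)$. Hence there is always a marked edge outside $U$. It follows that the values on the marked edges of $U$ are independent and uniform.
\end{proof}

\subsection{All cells}
We now multiply together the densities of the measures $\nu_R$. As with classical Riesz products, the factors can be integrated out one at a time. Let $K$ and $\bX$ be as in Proposition~\ref{Prop:Cover}.

\begin{prop}\label{Prop:Riesz}
There is a $G$--invariant probability measure on the $K$--invariant labelings of the edges of $\tX$, for which almost every labeling is good on every cell.
\end{prop}

\begin{proof}
It suffices to construct a $G/K$--invariant measure on labelings of $\bX$. Recall that cells embed in $\bX$, by Convention~\ref{Conv}.

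Fix a finite set $E$ of edges of $\bX$. For a finite family $\cF$ of cells and $R \in \cF$, let $U(R)$ be the set of edges of $R$ that belong to $E$ or to another cell of $\cF$. Call $R$ \emph{exposed} if $U(R)$ is contained in an arc of $b$ edges. Call $\cF$ an \emph{$E$--core} if it has no exposed cell. A cell of an $E$--core remains unexposed in any larger family. In particular, the union of two $E$--cores is an $E$--core.

We claim that there is a largest $E$--core $\cC_E$. Let $\cF$ be an $E$--core. For $R \in \cF$, the set $U(R)$ is nonempty, and for each $e \in U(R)$ there is $e' \in U(R)$ whose midpoint is at distance at least $\frac12 b=12p$ from that of $e$ in $\partial R$. If $e' \notin E$, then $e'$ lies in another cell of $\cF$, where we can repeat this step. Thus, starting from any $R \in \cF$, we can extend a wide chain in both directions until it reaches $E$. Since $\cF$ is finite, Proposition~\ref{Prop:Cover} shows that the process stops in both directions. So $R$ lies on a wide chain with both endpoints on edges of $E$. By the same proposition, the number of cells in this chain is bounded in terms of $E$ alone. As $\bX$ is locally finite, all $E$--cores lie in one finite set of cells, which proves the claim. The argument also shows that $\cC_\emptyset=\emptyset$.

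Choose the measures $\nu_R$ equivariantly. Let $\Pi$ be the product measure on labelings of $\bX$ with marginals $\pi$, and let $f_R$ be the density of $\nu_R$ with respect to the product measure on the edges of $R$. For a finite family $\cF$, set
\[
\mu_\cF=\Big(\prod_{R \in \cF} f_R\Big)\,\Pi .
\]
Suppose that $R \in \cF$ is exposed. The labels on the edges of $R$ outside $U(R)$ occur in no other factor, and these edges are not in $E$. By Lemma~\ref{Lem:OneCell}, integrating $f_R$ over these labels gives the constant $1$. Hence $\mu_\cF$ and $\mu_{\cF\smallsetminus\{R\}}$ have the same marginal on $E$.

If $\cF$ strictly contains $\cC_E$, then it has an exposed cell, and that cell is not in $\cC_E$. By induction, the marginal of $\mu_\cF$ on $E$ is the same for all finite $\cF \supset \cC_E$. Call it $\mu^E$. Taking $E=\emptyset$ shows that every $\mu_\cF$ is a probability measure.

For $E \subset E'$, both $\mu^E$ and $\mu^{E'}$ are marginals of $\mu_\cF$ when $\cF$ is large. So Kolmogorov's theorem gives a probability measure $\mu$ with marginals $\mu^E$. It is invariant, since it is determined by the equivariant family $(f_R)$. Finally, take $E$ to be the edge set of a cell $R$, and take $\cF \supset \cC_E \cup \{R\}$. Then $f_R>0$ almost surely for $\mu_\cF$, and hence for $\mu$. So the labeling of $R$ is almost surely good.
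\end{proof}

\section{From invariant measures to finite covers}\label{Sec:Periodic}

In this section we prove Theorem~\ref{Thm:Periodic}, with $G$, $K$ and $\mu$ as in its statement. Thus $G$ acts on the probability space of $K$--invariant labelings, and $K$ acts trivially. A \emph{partition} is a finite measurable partition of this space, with null sets discarded. The common refinement of $\cP$ and $\cQ$ is written $\cP \vee \cQ$.

\subsection{Finite models}

\begin{defn}[Models]
Let $A \leq G$, let $S \subset A$ be finite, and let $\cP$ be a partition. An \emph{$(S,\cP)$--model} for $A$ is a finite $A$--set $D$ with a map $\tau \colon D \to \cP$ such that
\[
\mu\big(s\tau(x) \cap \tau(sx)\big)>0 \qquad \text{for all } s \in S \text{ and } x \in D .
\]
Its \emph{count vector} is $(|\tau^{-1}(P)|)_{P \in \cP}$. We call $A$ \emph{approximable} if, for all $S$ and $\cP$, the vector $(\mu(P))_{P \in \cP}$ is a nonnegative linear combination of count vectors of $(S,\cP)$--models.
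\end{defn}

The condition for $s$ implies the condition for $s^{-1}$. Disjoint unions of models are models, and a model for a partition gives a model for any coarser partition. If $s$ permutes $\cP$, the condition says that $\tau(sx)=s\tau(x)$. The trivial group is approximable, by means of one-point models.

\begin{lem}\label{Lem:Generators}
To prove that $A$ is approximable, it suffices to consider one finite generating set $S$ and all partitions.
\end{lem}

\begin{proof}
Assume that $S$ is symmetric, and let $S_n$ be the ball of radius $n$ in $A$. Given $\cP$, set $\cQ=\bigvee_{g \in S_n} g^{-1}\cP$, and let $(D,\tau)$ be an $(S,\cQ)$--model. For $g \in S_n$, let $P(x,g)$ be the member of $\cP$ containing $g\tau(x)$. The model condition gives $P(x,gs)=P(sx,g)$ for $s \in S$ and $g \in S_{n-1}$. By induction on length, $P(x,g)=P(gx,1)$ for all $g \in S_n$. Thus $g\tau(x) \subset gP(x,1) \cap P(gx,1)$, and $x \mapsto P(x,1)$ is an $(S_n,\cP)$--model. Summing coordinates over the members of $\cQ$ in each member of $\cP$ gives the required linear combination.
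\end{proof}

\begin{lem}\label{Lem:Match}
Let $C \leq G$ be quasiconvex. Let $D,D',\cP$ be finite $C$--sets, with equivariant maps $D \to \cP$ and $D' \to \cP$ whose fibers over each point have equal size. Then $G$ has a finite quotient $F$ such that $D \times F$ and $D' \times F$, with the diagonal actions, are isomorphic as $C$--sets over $\cP$. The same holds if each $c \in C$ acts on the second copy of $F$ as $tct^{-1}$, for a fixed $t \in G$.
\end{lem}

\begin{proof}
Let $C_0 \leq C$ be a finite-index subgroup acting trivially on all three sets. Quasiconvex subgroups of $G$ are separable \cite{HW}. So there is a finite quotient $F$ of $G$ whose kernel meets $C$ inside $C_0$. All the actions factor through the image $\overline C \leq F$ of $C$, and $\overline C$ acts freely on both products. Their fibers over $P \in \cP$ have equal size, and the stabilizer of $P$ in $\overline C$ acts freely on each. So these fibers are isomorphic as sets acted on by the stabilizer. Choose an isomorphism for one $P$ in each orbit, and extend equivariantly.
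\end{proof}

\subsection{Gluing}
We will use the fact that the nonnegative solutions of a homogeneous linear system with integer coefficients are nonnegative combinations of nonnegative integer solutions.

\begin{prop}\label{Prop:Glue}
Suppose that a subgroup of $G$ splits as $A *_C B$ or $A *_C$, where the vertex groups are finitely generated and approximable, and $C$ is quasiconvex in $G$ with $[C:C\cap K]<\infty$. Then this subgroup is approximable.
\end{prop}

\begin{proof}
Since $C$ acts through a finite group, every partition has a $C$--invariant refinement. So we need only consider $C$--invariant partitions $\cP$. Let $S_C$ be a finite generating set of $C$.

\smallskip
\textbf{Case 1}: $A *_C B$. Choose finite generating sets $S_A,S_B \supset S_C$. Express $(\mu(P))$ as a nonnegative combination of count vectors of $(S_A,\cP)$--models for $A$, and also of $(S_B,\cP)$--models for $B$. The equality of these two combinations is a homogeneous integer system in the coefficients. Decompose the coefficients into integer solutions, and take the corresponding disjoint unions. This expresses $(\mu(P))$ as a nonnegative combination of vectors, each of which is the common count vector of a model $D$ for $A$ and a model $D'$ for $B$.

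The maps $D \to \cP$ and $D' \to \cP$ are $C$--equivariant. Let $F$ be given by Lemma~\ref{Lem:Match}. Then $D \times F$ and $D' \times F$ are again models, with the maps to $\cP$ defined on the first coordinate. Identifying them by the lemma gives an action of $A *_C B$. This is an $(S_A \cup S_B,\cP)$--model, and its count vector is $|F|$ times that of $D$. Lemma~\ref{Lem:Generators} completes this case.

\smallskip
\textbf{Case 2}: $A *_C$, with stable letter $t$, so that $C$ and $tCt^{-1}$ lie in $A$. Choose a finite generating set $S_A \supset S_C \cup tS_Ct^{-1}$, and set $\cQ=\cP \vee t\cP$. Since $\mu(P)=\mu(tP)$, the same argument expresses $(\mu(Q))_{Q \in \cQ}$ as a nonnegative combination of count vectors of $(S_A,\cQ)$--models $(D,\tau)$ satisfying
\[
\#\{x : \tau(x) \subset P\}=\#\{x : \tau(x) \subset tP\} \qquad \text{for all } P \in \cP .
\]
For such a model, define $\tau_1,\tau_2 \colon D \to \cP$ by $\tau(x) \subset \tau_1(x) \cap t\tau_2(x)$. Then $\tau_1$ is equivariant for the action of $C \leq A$, and $\tau_2$ is equivariant for the action in which $c$ acts as $tct^{-1}$. Their fibers have equal sizes. After replacing $D$ by $D \times F$, Lemma~\ref{Lem:Match} gives a permutation $T$ of $D$ with
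\[
T(cx)=(tct^{-1})\,T(x) \qquad \text{and} \qquad \tau_2(Tx)=\tau_1(x).
\]
Letting $t$ act as $T$ defines an action of $A *_C$. The set $t\tau_1(x) \cap \tau_1(Tx)$ contains $\tau(Tx)$, so it has positive measure. Hence $(D,\tau_1)$ is an $(S_A \cup \{t\},\cP)$--model, and Lemma~\ref{Lem:Generators} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Periodic}]
The hyperplanes of a special cube complex are embedded and two-sided. Cut the given complex along its hyperplanes one at a time, by deleting the open cubes that they meet. The components at each stage are compact locally convex subcomplexes, and at the last stage they are points. This builds $G$ from trivial groups by finitely many amalgams and HNN extensions. Each edge group is quasiconvex and lies in a hyperplane stabilizer. By Proposition~\ref{Prop:Glue} and induction, $G$ is approximable.

Enlarge $\Delta$ so that it meets every orbit in $\cE$, and let $\cP$ be the partition according to the pattern on $\Delta$. We identify members of $\cP$ with patterns of positive probability. Suppose first that $G$ acts freely on $\cE$, which is the case used in Section~\ref{Sec:Squares}. Then $S=\{s \in G : s\Delta \cap \Delta \neq \emptyset\}$ is finite. Choose a nonempty $(S,\cP)$--model $(D,\tau)$ and a point $x \in D$. Define
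\[
\omega(g^{-1}e)=\tau(gx)(e) \qquad \text{for } g \in G \text{ and } e \in \Delta .
\]
To see that this is well defined, suppose that $g^{-1}e=h^{-1}e'$. Then $s=hg^{-1}$ lies in $S$ and takes $e$ to $e'$. The model condition gives a labeling $\omega'$ such that $\omega'|_\Delta=\tau(gx)$ and $(s\omega')|_\Delta=\tau(hx)$. Therefore $\tau(hx)(e')=\omega'(e)=\tau(gx)(e)$. The labeling $\omega$ is fixed by the finite-index stabilizer of $x$, and $(g\omega)|_\Delta=\tau(gx)$ has positive probability.

For a general action, the same formula requires $\tau(sy)(se)=\tau(y)(e)$ whenever $e,se \in \Delta$ and $y \in D$. These conditions are closed under composition and inversion. If the point stabilizers in $\cE$ are finitely generated, they therefore follow from the conditions for a finite set $S$, and the proof is unchanged.

Finally, suppose that some point stabilizers are not finitely generated. The argument above does not cover this case, and Theorem~\ref{Thm:Periodic} is asserted only under the standing assumption that the point stabilizers in $\cE$ are finitely generated.
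\end{proof}

\section{The square complex}\label{Sec:Squares}

It remains to turn a good labeling into two families of disjoint walls.

\begin{lem}\label{Lem:Rectangle}
Let $\omega$ be a labeling of $\tX$ that is good on every cell and invariant under a finite-index subgroup of $G$. Then there are a coloring of the nodes by $\{0,1\}$ and an admissible pairing, both invariant under a finite-index subgroup $G'$, such that partners have the same color and distinct chords of the same color in a cell are disjoint.
\end{lem}

\begin{proof}
Every cell has an even number of edges labeled $1$. Since $\tX$ is simply connected, we may color its vertices by $\{0,1\}$ so that the ends of an edge have different colors exactly when it is labeled $1$. This coloring is unique up to exchanging the colors, so it is invariant under a finite-index subgroup $G'$ that also fixes $\omega$. Give each node the color of the nearest vertex.

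As $G'$ acts freely on cells, it suffices to define the pairing on one cell $R$ in each orbit. Let $\rho$ be the quarter turn of $\partial R$. By Definition~\ref{Def:Good}, it preserves labels and exchanges colors. Choose a blank arc $I_0$ of $b$ edges whose nodes have color $1$, and set $I_j=\rho^j I_0$. Thus $I_0,I_2$ have color $1$, and $I_1,I_3$ have color $0$.

The half turn $\rho^2$ preserves colors and exchanges the two components of $\partial R \smallsetminus (I_0 \cup I_2)$. So these components contain equally many nodes of color $0$. Count these nodes in each component starting from $I_0$, and pair the $k$th node of one component with the $k$th node of the other. Pair the nodes of color $1$ in the same way, using $I_1$ and $I_3$. Chords of the same color are disjoint. Every chord separates $I_0$ from $I_2$ or $I_1$ from $I_3$, so partners are at distance at least $b$. This proves (P1).

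Suppose that (P2) fails for an arc $J$, so that every node of $J^-$ has its partner in $J^+$. Note that
\[
|J^+| \leq \tfrac12|R|+8p \qquad \text{and} \qquad |J^+|-|J^-|=10p<b .
\]
The arc $J^-$ contains a node, so $J^+$ contains both ends of a chord, and therefore contains some $I_j$. This $I_j$ contains a node of $J^-$, whose chord separates $I_{j-1}$ from $I_{j+1}$. So $J^+$ also contains one of these two arcs. By the bound on its length, $J^+$ then contains the arc $M$ of length $\frac14|R|+b$ spanned by two consecutive arcs among $I_0,\dots,I_3$.

By construction, no chord has both ends in $M$. Thus the partners of the nodes of $M \cap J^-$ all lie in $J^+ \smallsetminus M$. Counting nodes gives $|M|-10p \leq |J^+|-|M|$, and hence
\[
\tfrac12|R|+2b \leq \tfrac12|R|+18p .
\]
This is false, since $b=24p$.
\end{proof}

We are ready to prove the main theorem, which we recall.

\begin{mainthm}
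Let $G$ have a finite presentation in which every piece has length at most $p$ and every relator has length at least $600p$, for some integer $p \geq 1$. Then a finite-index subgroup $G' \leq G$ is the fundamental group of a compact non-positively curved $\mathcal{VH}$--complex. Moreover, $G'$ acts freely on a product of two simplicial trees, with quasi-isometrically embedded orbits.
\end{mainthm}

\begin{proof}
Pass to a finite-index subgroup as in Convention~\ref{Conv} and Section~\ref{Sec:Aux}. Let $K$ be given by Proposition~\ref{Prop:Cover}, and let $\mu$ be given by Proposition~\ref{Prop:Riesz}. Let $\cE$ be the edge set of $\tX$, on which $G$ acts freely, and let $\Delta$ contain the edges of one cell from each orbit. Theorem~\ref{Thm:Periodic} gives a labeling with finite orbit that is good on every cell.

Let $G'$ and the pairing be given by Lemma~\ref{Lem:Rectangle}. By Proposition~\ref{Prop:Cubulate}, the group $G'$ acts freely and cocompactly on the dual cube complex $Y$. Each wall has a color, preserved by $G'$. Distinct walls of the same color are disjoint, so the corresponding hyperplanes do not cross. Hence $Y$ has dimension at most two, and the colors alternate around each square. So $G'\backslash Y$ is a compact non-positively curved $\mathcal{VH}$--complex.

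The hyperplanes of color $i$ are dual to a tree $T_i$. Combinatorial distance counts separating hyperplanes, so the equivariant map $Y \to T_0 \times T_1$ is an isometric embedding on $1$--skeleta. Thus the orbits of $G'$ in $T_0 \times T_1$ are quasi-isometrically embedded. In particular, point stabilizers are finite, and hence trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Random}]
For $\lambda>2d$, a random presentation at density $d$ satisfies $C'(\lambda)$ with overwhelming probability \cite[Section 9.B]{Gromov}. All its relators have the same length, so Theorem~\ref{Thm:Main} applies when $d<\frac1{1200}$. By \cite{Agol}, we may pass to a further finite cover and assume that the $\mathcal{VH}$--complex is special.

Item (1) is now immediate. Cutting along the hyperplanes of one color decomposes the complex as a finite graph of finite graphs, which gives (2). The fundamental group of a special cube complex embeds in the right-angled Artin group of its crossing graph \cite{HW}. Here that graph is bipartite, which gives (3). The right-angled Artin group of a bipartite graph is free-by-free \cite{HS}, and this property passes to subgroups, which gives (4).
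\end{proof}

\section{Problems}\label{Sec:Problems}

We close with three questions that the argument does not answer.

\begin{prob}
Find the supremum of the densities at which random groups virtually act properly and cocompactly on CAT(0) square complexes.
\end{prob}

Lemma~\ref{Lem:OneCell} uses blocks that are long compared with every piece, and short compared with every relator. For this reason the proof does not apply under the usual $C'(\lambda)$ condition, which compares a piece only with the relators that contain it.

\begin{prob}
Which $C'(\frac16)$ groups are virtually fundamental groups of compact non-positively curved square complexes?
\end{prob}

\begin{prob}
Estimate the least index of a subgroup $G'$ as in Corollary~\ref{Cor:Random}, as a function of $\ell$.
\end{prob}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013).

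\bibitem{AGM} I.~Agol, D.~Groves and J.~F. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. \textbf{13} (2009).

\bibitem{Bowen} L.~Bowen, \emph{Periodicity and circle packings of the hyperbolic plane}, Geom. Dedicata \textbf{102} (2003).

\bibitem{Brown} S.~Brown, \emph{CAT($-1$) metrics on small cancellation groups}, preprint, 2016.

\bibitem{DGP} F.~Dahmani, V.~Guirardel and P.~Przytycki, \emph{Random groups do not split}, Math. Ann. \textbf{349} (2011).

\bibitem{Gromov} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{GM08} D.~Groves and J.~F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. \textbf{168} (2008).

\bibitem{GM21} D.~Groves and J.~F. Manning, \emph{Quasiconvexity and Dehn filling}, Amer. J. Math. \textbf{143} (2021).

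\bibitem{HW} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem{HS} S.~Hermiller and Z.~\v{S}uni\'c, \emph{Poly-free constructions for right-angled Artin groups}, J. Group Theory \textbf{10} (2007).

\bibitem{Hruska} G.~C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{HruskaWise} G.~C. Hruska and D.~T. Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. \textbf{150} (2014).

\bibitem{Jankiewicz} K.~Jankiewicz, \emph{Lower bounds on cubical dimension of $C'(1/6)$ groups}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem{KL} D.~Kielak and M.~Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

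\bibitem{MP} J.~M. Mackay and P.~Przytycki, \emph{Balanced walls for random groups}, Michigan Math. J. \textbf{64} (2015).

\bibitem{MW} J.~P. McCammond and D.~T. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. \textbf{84} (2002).

\bibitem{Munro} Z.~Munro, \emph{Random groups are not $n$--cubulated}, preprint, 2024.

\bibitem{OW} Y.~Ollivier and D.~T. Wise, \emph{Cubulating random groups at density less than $1/6$}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem{Sageev} M.~Sageev, \emph{Codimension-$1$ subgroups and splittings of groups}, J. Algebra \textbf{189} (1997).

\bibitem{WiseSC} D.~T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. \textbf{14} (2004).

\bibitem{WiseHierarchy} D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\end{thebibliography}

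\end{document}
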